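\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{thmtools,thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\defbox}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}\par\medskip}

\title{A PTAS for stochastic scheduling\\ with arbitrary distributions on many machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

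\begin{document}
\maketitle

\begin{abstract}
We consider the non-preemptive scheduling of $N$ jobs with independent random processing times on $m$ identical machines, with the objective to minimize the expected total completion time. For general distributions, the known performance guarantees grow with the variability of the processing times or linearly with $m$. Approximation schemes were recently obtained for Bernoulli-type jobs. We give a polynomial-time $(1+\eps)$-approximation for \emph{arbitrary} distributions whenever $m\ge C_\eps\log^5N$, where $C_\eps$ depends only on $\eps$. The policy uses no additional machines and is compared with an optimal adaptive policy. The result extends to positive integer weights, with $N$ replaced by the total weight. The proof first constructs a ``skeleton'', which orders the jobs so that a certain number of machines stays free for every job that is still waiting. It then shows that the skeleton can be cut into blocks that may be optimized separately. Each block is scheduled by a linear program on the machines that are actually free at that time.
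\end{abstract}

\tableofcontents

\section{Introduction, Related Work, and Results}

We study how to schedule $N$ jobs on $m$ identical machines, without preemption, so that the sum of completion times is small. If processing times are known, it is optimal to start the shortest jobs first~\cite{BCS74}. If only their distributions are known, it is a long-standing question whether a constant approximation factor can be achieved for all distributions. We show that any factor $1+\eps$ can be achieved, provided that the number of machines is at least polylogarithmic in the number of jobs.

\paragraph{Stochastic scheduling.}
Job $j$ has a weight $w_j$ and a random processing time $X_j\ge0$. The $X_j$ are independent and their distributions are part of the input. A solution is a \emph{policy}~\cite{MRW84}, which decides over time which jobs to start and may leave machines idle. It must be non-anticipatory: it learns $X_j$ only by running $j$ and observing when it ends. The cost of a policy is $\E[\sum_jw_jC_j]$, where $C_j$ is the completion time of $j$. An $\alpha$-approximation is a policy whose cost is at most $\alpha$ times that of any other policy.

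\paragraph{Optimal policies and lower bounds.}
For unit weights, shortest expected processing time first is optimal when the distributions are stochastically ordered~\cite{WVW86}. Its weighted version is asymptotically optimal for many jobs, under assumptions on the distributions~\cite{W92}. In general, computing the optimal cost is \#P-hard already for unit weights and two-point distributions~\cite{MPUZ26,H26}. Simple classes of policies also perform poorly. Let $\Delta$ be the largest squared coefficient of variation of the $X_j$. Index policies can lose a factor $\Omega(\Delta^{1/4})$~\cite{EFMM19}, and policies that fix the machine assignment in advance can lose a factor $\Omega(\Delta)$~\cite{SSU16}.

\paragraph{Approximation and earlier work.}
A line of work starting with M\"ohring, Schulz, and Uetz~\cite{MSU99} gives guarantees of order $1+\Delta$; see, e.g., \cite{SSU16,JS18}. The guarantees that do not depend on $\Delta$ concern unit weights. For general distributions, Im, Moseley, and Pruhs~\cite{IMP15} obtain the factor $O(\log^2N+m\log N)$. For $m=\Omega(\log N)$ they also obtain a constant factor, but their policy then uses $(1+\eps)m$ machines while the optimum uses $m$. This is the result closest to ours.

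Later progress is on Bernoulli-type jobs, whose processing time is either $0$ or a given size. Gupta, Moseley, and Zhou~\cite{GMZ23} give an $\tilde O(\sqrt m)$-approximation and ask whether the dependence on both $\Delta$ and $m$ can be overcome. Antoniadis, Hoeksma, Schewior, and Uetz~\cite{AHSU25} give a PTAS for a constant number of sizes, and an $O(\log N)$-approximation in quasi-polynomial time for arbitrary sizes. Hwang~\cite{H26} improves the latter to a quasi-polynomial-time approximation scheme and gives a polynomial-time $m$-approximation. These papers use that a Bernoulli-type job reveals its processing time when it starts, and that jobs of equal size can be ordered by probability. General distributions have neither property.

\paragraph{Overview of model and main results.}
We allow arbitrary distributions, given as lists of rational values and probabilities. Weights are positive integers with sum $W$, so $W=N$ for the total completion time.

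\begin{restatable}{theorem}{mainthm}\label{thm:main}
For every $\eps\in(0,1]$ there is a constant $C_\eps=2^{O(\eps^{-14})}$ with the following property. If $m\ge C_\eps\log^5W$, then there is a randomized policy on $m$ machines that is a $(1+\eps)$-approximation for the expected total weighted completion time. Its running time is polynomial in $W$ and the input size, with a degree independent of $\eps$.
\end{restatable}

For unit weights, the performance guarantee thus tends to $1$ as $m/\log^5N\to\infty$, uniformly over all distributions. To our knowledge, no constant guarantee was known in this range of $m$ without additional machines, and none in polynomial time even for Bernoulli-type jobs. The theorem also holds against policies that learn each processing time at the moment they start the job. It gives nothing for smaller $m$, where for unit weights the bound of~\cite{IMP15} is already polylogarithmic.

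\paragraph{Overview of methodological contribution.}
Having many machines does not make the randomness negligible. Take $N=m/q$ jobs that have length $1$ with probability $q\le 1/m$ and length $0$ otherwise. In expectation they fit exactly on the machines, so a linear program that bounds expected loads sees no waiting. The optimal cost, however, is $\Theta(\sqrt m/q)$, and all but a lower-order term of it is caused by fluctuations. Leaving $\eps m$ machines unused raises the cost to $\Theta(\eps m/q)$. A near-optimal policy must therefore react to the fluctuations, and the lower bound must account for them.

Our policy solves a sequence of linear programs, each for a \emph{block} of jobs and on the machines that earlier blocks have actually left free. Three things have to be shown.
\begin{enumerate}[label=(\roman*)]
\item Blocks can be chosen online such that, at each boundary, the waiting jobs have small weight and enough machines remain free for them. This is the role of the skeleton.
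\item An optimal policy gains little by moving work across boundaries. We price machine time at the waiting weight per free machine. A block can borrow machine time at the price of its first boundary and profit from unused time at the price of its second. Summed over all blocks, these payments are covered by the optimal policy.
\item A reserve of polylogarithmically many machines is affordable. When the machines are nearly full, either the number of long jobs fluctuates by much more than the reserve, or the jobs are so predictable that their processing times pay for it.
\end{enumerate}
Several ingredients are known. The time-indexed linear program is that of Skutella, Sviridenko, and Uetz~\cite{SSU16}. Rounding a relaxation independently and using concentration for large $m$ is from~\cite{IMP15}. Batches of jobs and the count of machines not blocked by long jobs appear in~\cite{GMZ23}. The random choice of boundaries is the shifting technique~\cite{HM85}, and our treatment of failure events follows~\cite{GMZ23,H26}.

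\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and states the only inequality that we use about the optimal policy. Section~\ref{sec:skeleton} constructs and analyzes the skeleton. Section~\ref{sec:blocks} proves the structural theorem on blocks, and Section~\ref{sec:lp} turns it into a policy. Three auxiliary proofs are in Appendix~\ref{app}.

\section{Notation and Preliminaries}\label{sec:prelim}

Let $J$ be the set of jobs, $w(A)=\sum_{j\in A}w_j$, and $\mu=\sum_jw_j\E[X_j]$. A policy with start times $S_j$ has cost $\mu+\sum_jw_j\E[S_j]$. We assume $\mu>0$ and $m<N$, as otherwise all jobs can start at time $0$.

\paragraph{Parameters.}
Let $\gamma=\Theta(\eps)$ be a sufficiently small power of $1/2$. Throughout, $O(\cdot)$ hides only absolute constants. With $\ell=\lceil\log_2W\rceil$, set
\[
H=\gamma^{-14},\quad K=\gamma^{-9},\quad \ph=4^{-H},\qquad
\delta=\ph^{-2}\ell^2,\quad m_0=\ph^{-4}\ell^2,\quad D=\ph^{-6}\ell^2 .
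\]
We assume $m\ge\ph^{-13}\ell^5$, which determines $C_\eps$. In particular $W>m\ge 2^{26H}$.

\paragraph{Integer times.}
Scale time so that $\mu=W^3$, and replace each $X_j$ by $\lfloor X_j\rfloor+1$. A policy for the rounded instance can be run on the original one with the same start times. From now on $X_j$ denotes the rounded value, while $\mu$ keeps its value. Then $\sum_jw_j\E[X_j]\le2W^3$. A job started in \emph{slot} $s$ occupies the slots $s,\dots,s+X_j-1$. For integers $t\ge0$ and $A\subseteq J$, define
\[
Q_j(t)=\Pr[X_j>t],\qquad e_j(t)=\E[\min\{X_j,t\}]=\sum_{s<t}Q_j(s),
\]
\[
Z_t(A)=|\{j\in A: X_j>t\}|,\qquad Q_A(t)=\E[Z_t(A)]=\sum_{j\in A}Q_j(t),
\]
and put $e_j(t)=0$ for $t<0$. On $t\ge0$ the function $e_j$ is concave. Hence $e_j(t)/t$ is non-increasing, $Q_j(t)\le e_j(t)/t$, and $e_j(t')\le e_j(t)+t'Q_j(t)$ for $t\le t'$.

\paragraph{The benchmark.}
Fix any policy for the original instance, and let $\OPT\ge\mu$ be its cost. It may learn each processing time when it starts the job.

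\begin{lemma}\label{lem:bench}
There are integer start times $S_j^*\ge W$ for the rounded instance such that at most $m$ jobs occupy any slot, and $\Gamma:=\sum_jw_jS^*_j$ satisfies $\E[\Gamma]\le\OPT-\mu+3W^2\le\OPT$. Moreover, the jobs are started in a sequence in which each job and its start time are determined by the benchmark's coins and the original processing times of the preceding jobs.
\end{lemma}

Let $U(t)=w(\{j:S_j^*>t\})$ be the waiting weight of the benchmark, so that $\Gamma=\sum_{t\ge0}U(t)$. Let $u_j(t)=Q_j(t-S_j^*)$ if $S_j^*\le t$, and $u_j(t)=0$ otherwise.

\begin{lemma}\label{lem:good}
Let $\mathcal A$ be a fixed family of at most $2^{20\ell^2}$ sets of jobs. There is an event $\G$ of probability at least $1-W^{-30}$ on which the following hold for all $A\in\mathcal A$ and all integers $0\le t\le t'\le W^5$.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item Each of $Y=Z_t(A)$ and $Y=Z_t(A)-Z_{t'}(A)$ satisfies $|Y-\E[Y]|\le\ph\,\E[Y]+\delta$.
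\item $\displaystyle(1-\ph)\sum_{j\notin A}u_j(t)\ \le\ m-Z_{t'}(A)+(1+\ph)\sum_{j\in A:\,S_j^*>t}Q_j(t')+2\delta .$
\end{enumerate}
\end{lemma}

Inequality (G2) keeps the \emph{realized} number of long jobs in $A$. Only the ways in which the benchmark deviates from $A$ are replaced by expectations. This is how fluctuations enter our lower bound.

\section{Basic Ideas and the Skeleton}\label{sec:skeleton}

\paragraph{Overview.}
The skeleton does not run any jobs. It \emph{selects} them in stages, where stage $i$ corresponds to the time scale $2^i$. It maintains a non-decreasing \emph{rate} $y$ and keeps at least $y$ machines free for each unit of unselected weight. One may think of $1/y$ as the price of a machine. A job is eligible if it needs little more than $yw_j$ machines in expectation. Selection stops only when the machines are essentially exhausted, and this will give a lower bound on the benchmark. Stage $i$ uses the outcomes of only those jobs that were selected at least $H$ stages earlier, so our policy can compute the skeleton $H$ stages ahead.

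\paragraph{Details.}
Let $L=H+4\ell+4$ and $T_i=2^i$. We write $A_i$ for the set of jobs selected by the end of stage $i$, and $R_i=J\setminus A_i$ and $B_i=A_i\setminus A_{i-1}$. The rate at the end of stage $i$ is $y_i$. The stages are $H,\dots,L$, and for $i<H$ we put $A_i=\emptyset$ and $y_i=1/(4W)$. The \emph{demand} of job $j$ at scale $l$ and its \emph{claim} at rate $y$ are
\[
a_j(l)=(1+5\ph)\frac{e_j(T_l)}{T_l},\qquad
\kappa_j(l)=\begin{cases}a_j(l)&\text{if }yw_j\le a_j(l)\le(1+\gamma)yw_j,\\ yw_j&\text{otherwise.}\end{cases}
\]
Demands are at most $2$ and non-increasing in $l$. In stage $i$ we also keep machines free for a dummy weight
\[
n_i=\frac{\gamma^2}{H}\sum_{h=1}^H2^{-h}w(R_{i-h})=\frac{\gamma^2}{HT_i}\sum_{h=i-H}^{i-1}T_h\,w(R_h).
\]
The sequence $n_i$ is non-increasing, and $n_i\le w(R_{i-H})$. Finally, the skeleton holds estimates $c(l)$ of the number of free machines at scale $l$, initially $-\infty$. With $R$ the current set of unselected jobs, the invariant of stage $i$ is
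\begin{equation}\label{eq:inv}
\sum_{j\in R}\kappa_j(l)+n_iy\ \le\ c(l)\qquad\text{for all }l=i,\dots,L .
\end{equation}

\defbox{\textbf{Stage $i$ of the skeleton.} Let $F=A_{i-H}$. Read the number $Z_{T_{i-H}}(F)$, compute
\[
\hat c_i=m-m_0-Z_{T_{i-H}}(F)+(1-\ph)\bigl(Q_F(T_{i-H})-Q_F(T_i)\bigr)-(1+5\ph)\,Q_{A_{i-1}\setminus F}(T_i),
\]
and replace $c(l)$ by $\max\{c(l),\hat c_i\}$ for all $l\ge i$. Then, as long as one of the following operations preserves \eqref{eq:inv}, perform it, breaking ties by a fixed rule.
\begin{itemize}[nosep]
\item \emph{Raise:} if $y<2$, multiply $y$ by $1+\gamma$.
\item \emph{Select:} take a job $j\in R$ that is \emph{eligible}, meaning $a_j(i)\le(1+\gamma)^3yw_j$. Remove it from $R$ and subtract $a_j(l)$ from $c(l)$ for all $l\ge i$.
\end{itemize}}

All rates lie in $\mathcal Y=\{(1+\gamma)^p/(4W):p=0,1,\dots\}\cap(0,3)$. For $y\in\mathcal Y$ and $H\le i\le L$, let
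\[
M(y,i)=\{j:Q_j(T_i)\le2yw_j\}.
\]
The skeleton reads one integer per stage, so it has at most $(N+1)^L$ possible runs. Let $\mathcal A$ consist of the sets $M(y,i)$ and of all differences $A_i\setminus A_h$ in all these runs. Then $|\mathcal A|\le2^{20\ell^2}$, and from now on $\G$ is the corresponding event of Lemma~\ref{lem:good}.

\subsection{The skeleton is safe and tight}

Call stage $i\ge H$ \emph{active} if $R_i\ne\emptyset$. For $j\in R_{i-1}$ let $b_{ji}=\min\{a_j(i),(1+\gamma)^3y_iw_j\}$.

\begin{lemma}\label{lem:basic}
In every run the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Invariant \eqref{eq:inv} is maintained, $c(l)$ is non-decreasing in $l$, and $R_{L-H}=\emptyset$.
\item Each $j\in A_i$ has $a_j(i)\le(1+\gamma)^3y_iw_j$. Hence $Q_j(t)\le(1+\gamma)^3y_iw_j$ for $t\ge T_i$.
\item If stage $i$ is active, then $\hat c_i\le\sum_{j\in R_{i-1}}b_{ji}-\gamma y_iw(R_i)+2n_iy_i+2$.
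\end{enumerate}
\end{lemma}
\begin{proof}
(i) After the first update we have $c(l)=m-m_0\ge1$, and the left side of \eqref{eq:inv} is at most $1$. Passing to the next stage does not increase $n_i$ or decrease $c(l)$. Updates and selections keep $c(l)$ monotone in $l$. A job with $a_j(i)\le yw_j$ can always be selected, because then $a_j(l)\le\kappa_j(l)$ for all $l\ge i$. For $i=L-H$ we have $T_i\ge16W^4$, so all jobs satisfy $a_j(i)\le2\E[X_j]/T_i\le1/(4W)\le y$.

(ii) The job was eligible when it was selected, its demand does not increase, and the rate does not decrease.

(iii) Consider the end of the stage and write $y=y_i$. We have $y<2$, since otherwise every job could be selected. We claim that some $l\ge i$ satisfies
\begin{equation}\label{eq:tight}
c(l)\le\sum_{j\in R_i}(b_{ji}-\gamma yw_j)+2n_iy+2 .
\end{equation}
Suppose first that no job of $R_i$ is eligible, so that $b_{ji}=(1+\gamma)^3yw_j$. Raising $y$ would violate \eqref{eq:inv} at some $l$, and the claims at the raised rate are at most $(1+\gamma)^2yw_j$. This gives \eqref{eq:tight}.

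Otherwise, selecting any eligible $j\in R_i$ would violate \eqref{eq:inv} at some scale $l_j$. Then $a_j(l_j)>\kappa_j(l_j)$, which means $a_j(l_j)>(1+\gamma)yw_j$, and the slack of \eqref{eq:inv} at $l_j$ is less than $2$. Let $l$ be the smallest of the scales $l_j$. Every eligible $j\in R_i$ has $b_{ji}=a_j(i)\ge a_j(l)>(1+\gamma)yw_j$ and $\kappa_j(l)=yw_j$. Every other $j\in R_i$ has $b_{ji}=(1+\gamma)^3yw_j$ and $\kappa_j(l)\le(1+\gamma)yw_j$. In both cases $\kappa_j(l)\le b_{ji}-\gamma yw_j$, and \eqref{eq:tight} follows.

Finally, $\hat c_i\le c(i)+\sum_{j\in B_i}a_j(i)$ and $c(i)\le c(l)$, and $a_j(i)=b_{ji}$ for $j\in B_i$.
\end{proof}

For $j\in A_i$, let $o_{ji}=a_j(i)$ if $j\in B_i$, and $o_{ji}=(1+5\ph)Q_j(T_i)$ otherwise. In both cases $(1+5\ph)Q_j(T_i)\le o_{ji}\le a_j(i)$.

\begin{lemma}[Safety]\label{lem:safe}
On $\G$, for all $i\ge H$ and $i-H\le h\le i$,
\[
\sum_{j\in A_i\setminus A_h}o_{ji}+\bigl(w(R_i)+n_i\bigr)y_i+\frac{m_0}2\ \le\ m-Z_{T_i}(A_h).
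\]
\end{lemma}
\begin{proof}
Let $p\le i$ be the last stage whose update set $c(i)$ to $\hat c_p$, and let $F=A_{p-H}\subseteq A_h$. At the end of stage $i$ we have $c(i)=\hat c_p-\sum_{j\in A_i\setminus A_{p-1}}a_j(i)$. By (G1),
\[
Z_{T_i}(F)\le Z_{T_p}(F)\le Z_{T_{p-H}}(F)-(1-\ph)\bigl(Q_F(T_{p-H})-Q_F(T_p)\bigr)+\delta .
\]
Hence $c(i)\le m-m_0+\delta-Z_{T_i}(F)-\sum_{j\in A_i\setminus F}o_{ji}$. Again by (G1), $Z_{T_i}(A_h\setminus F)\le\sum_{j\in A_h\setminus F}o_{ji}+\delta$. Now use $c(i)\ge(w(R_i)+n_i)y_i$, which follows from \eqref{eq:inv}, and $2\delta\le m_0/2$.
\end{proof}

Let $s_i=m-Z_{T_i}(A_{i-1})$ be the true number of machines that are free for stage $i$. We collect all error terms in
\[
\eta_i=\ph\,w(R_{i-H})+n_i+m_0/y_i .
\]

\begin{lemma}[Tightness]\label{lem:tight}
On $\G$, every active stage $i$ satisfies
\[
0\le s_i\le\sum_{j\in R_{i-1}}b_{ji}-\gamma y_iw(R_i)+O(y_i\eta_i)\le2y_iw(R_{i-1})+O(y_i\eta_i).
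\]
\end{lemma}
\begin{proof}
With $F=A_{i-H}$, put $z=m-Z_{T_{i-H}}(F)$, $d=Q_F(T_{i-H})-Q_F(T_i)$ and $q=Q_{A_{i-1}\setminus F}(T_i)$. Lemma~\ref{lem:safe} gives $s_i\ge0$ and $z\ge0$, and Lemma~\ref{lem:basic}(ii) gives $q\le2y_iw(R_{i-H})$. By definition, $\hat c_i=z-m_0+(1-\ph)d-(1+5\ph)q$. By (G1),
\[
s_i\le z+(1+\ph)d-(1-\ph)q+2\delta\le\hat c_i+2\ph d+6\ph q+2m_0 .
\]
Moreover, $(1-\ph)d\le\hat c_i+m_0+2q=O(y_iw(R_{i-H})+m_0)$ by Lemma~\ref{lem:basic}(iii). So $s_i\le\hat c_i+O(y_i\eta_i)$, and a second application of Lemma~\ref{lem:basic}(iii) completes the proof.
\end{proof}

\subsection{The cost of the skeleton}

We measure the skeleton by $\Psi=\sum_{i=0}^LT_i\,w(R_i)$. The cost of the $m_0$ reserved machines will be bounded by
\[
\Xi=\sum_{i=H}^L\ \sum_{y\in\mathcal Y}\frac{m_0T_i}{y}\cdot\one\bigl[Z_{T_i}(M(y,i))\ge m-D\bigr].
\]

\begin{lemma}\label{lem:psi}
On $\G$ we have $\Psi=O(\gamma^{-4})\,(\Gamma+\Xi+2^HW)$.
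\end{lemma}
\begin{proof}
In this proof $i$ ranges over the active stages. Let $t_i=\gamma^2T_i$, and for $j\in R_{i-1}$ let
\[
z_{ji}=\min\{e_j(t_i)/y_i,\ w_jT_i\}.
\]
By (G2) with $A=A_{i-1}$ and $t'=T_i$, and by Lemma~\ref{lem:basic}(ii),
\begin{equation}\label{eq:stagecap}
(1-\ph)\sum_{j\in R_{i-1}}u_j(t)\le s_i+3y_iU(t)+2\delta\qquad\text{for all }t\le T_i .
\end{equation}

\emph{A single stage.} Let $j\in R_{i-1}$. If $S_j^*>t_i$, we use $b_{ji}\le2y_iw_j$. Otherwise $u_j(t_i)\ge Q_j(t_i)$, and $e_j(T_i)\le e_j(t_i)+T_iQ_j(t_i)$ gives $b_{ji}\le(1+5\ph)u_j(t_i)+2y_iz_{ji}/T_i$. With \eqref{eq:stagecap} for $t=t_i$ we get
\[
\sum_{j\in R_{i-1}}b_{ji}\le(1+7\ph)s_i+O\bigl(y_iU(t_i)+\delta\bigr)+\frac{2y_i}{T_i}\sum_{j\in R_{i-1}}z_{ji}.
\]
By Lemma~\ref{lem:tight}, $\ph s_i=O(y_i\eta_i)$, and the left side is at least $s_i+\gamma y_iw(R_i)-O(y_i\eta_i)$. So $s_i$ cancels. We multiply by $T_i/y_i$ and sum over $i$. Since $U$ is non-increasing, $\sum_iT_iU(t_i)\le2\gamma^{-2}\Gamma$. This yields
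\begin{equation}\label{eq:psi1}
\gamma(\Psi-2^HW)\le O\Bigl(\gamma^{-2}\Gamma+\sum_iT_i\eta_i+\sum_i\sum_{j\in R_{i-1}}z_{ji}\Bigr).
\end{equation}

\emph{The terms $z_{ji}$.} Let $I_H$ be the set of slots $t<2t_H$, and for $i>H$ let $I_i$ be the set of slots $t_i\le t<2t_i$. Define
\[
P_j=\sum_{i:\,j\in R_{i-1}}\ \sum_{t\in I_i}u_j(t)/y_i .
\]
By \eqref{eq:stagecap}, Lemma~\ref{lem:tight} and $|I_i|\le2\gamma^2T_i$, we have $\sum_jP_j=O(\gamma^2\Psi+\sum_iT_i\eta_i+\Gamma)$.

Let $j\in R_{i-1}$. If $S_j^*\le t_i$, then $\sum_{t<2t_i}u_j(t)\ge e_j(t_i)$. All these slots enter $P_j$ with a factor at least $1/y_i$, so $z_{ji}\le P_j$. If $S_j^*>t_i$, then $z_{ji}\le\gamma^{-2}w_jS_j^*$. Let $i(j)$ be the stage that selects $j$, and let $p=2\log_2(1/\gamma)$. We use these two bounds for $i>i(j)-p$, and $z_{ji}\le w_jT_i$ for smaller $i$. Since $\sum_jw_jT_{i(j)}\le2\Psi$,
\begin{equation}\label{eq:psi2}
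\sum_i\sum_{j\in R_{i-1}}z_{ji}\le\sum_j\Bigl(pP_j+p\gamma^{-2}w_jS_j^*+2\gamma^2w_jT_{i(j)}\Bigr)=O(p)\Bigl(\gamma^2\Psi+\sum_iT_i\eta_i+\gamma^{-2}\Gamma\Bigr).
\end{equation}

\emph{The error terms.} We have $\sum_iT_in_i\le\gamma^2\Psi$ and $\sum_iT_i\ph\,w(R_{i-H})\le\ph2^H\Psi\le\gamma^2\Psi$. The latter bound also covers $T_im_0/y_i$ for the stages with $m_0/y_i\le\ph\,w(R_{i-H})$. In every other stage $y_iw(R_{i-H})<m_0/\ph$, so Lemma~\ref{lem:tight} gives $s_i=O(m_0/\ph)\le D$. As $A_{i-1}\subseteq M(y_i,i)$, the term $T_im_0/y_i$ then occurs in $\Xi$. Thus $\sum_iT_i\eta_i\le3\gamma^2\Psi+\Xi$.

Inserting this and \eqref{eq:psi2} into \eqref{eq:psi1}, the coefficient of $\Psi$ on the right is $O(p\gamma^2)\le\gamma/2$. The lemma follows.
\end{proof}

To bound $\Xi$, we use that nearly filling the machines is not much more likely than overfilling them.

\begin{lemma}\label{lem:anti}
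Let $Z$ be a sum of independent indicator variables, each with mean at most $1/2$, and let $m'\in[m/2,m]$ be an integer. Then $\Pr[Z\ge m'-D]\le3\Pr[Z\ge m'+D]+W^{-30}$.
\end{lemma}

\begin{theorem}\label{thm:skeleton}
$\E[\one_\G\Psi]=O(\gamma^{-4})\,\OPT$.
\end{theorem}
\begin{proof}
Since $2^HW\le\mu\le\OPT$, by Lemma~\ref{lem:psi} it suffices to show $\E[\Xi]=O(\OPT)$. We use twice that the sum of $1/y$ over all $y\in\mathcal Y$ with $1/y\le x$ is at most $2x/\gamma$. For a pair $(y,i)$, let $M'$ be the set of jobs $j\in M(y,i)$ with $Q_j(T_i)>1/2$.

Consider first the pairs with $Q_{M'}(T_i)\ge m/4$. Jobs in $M'$ have $w_j\ge1/(4y)$, so $1/y\le\frac{16}m\sum_jw_jQ_j(T_i)$. As $\sum_iT_iQ_j(T_i)\le2\E[X_j]$, these pairs contribute $O(m_0/(\gamma m))\,\mu\le\OPT$ to $\Xi$.

For any other pair, $Z_{T_i}(M')\le m/2$ except with probability $W^{-30}$, by a Chernoff bound. Conditioning on $Z_{T_i}(M')$ and applying Lemma~\ref{lem:anti} to the remaining jobs, we get for $Z=Z_{T_i}(M(y,i))$ that
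\[
\Pr[Z\ge m-D]\le3\Pr[Z\ge m+D\text{ and }\G]+O(W^{-30}).
\]
On the event on the right, (G2) with $A=M(y,i)$ and $t=t'=T_i$ gives $0\le-D+3yU(T_i)+2\delta$, that is, $1/y\le6U(T_i)/D$. As $\sum_iT_iU(T_i)\le2\Gamma$, these pairs contribute at most $O(m_0/(\gamma D))\,\E[\Gamma]+O(1)=O(\OPT)$ to $\E[\Xi]$. Here the terms $O(W^{-30})$ sum to $O(1)$, because there are at most $W$ pairs and each has a coefficient at most $4W^7$.
\end{proof}

\section{Structural Theorem for Blocks}\label{sec:blocks}

\paragraph{Overview.}
We cut the skeleton after every $H$-th stage. For each resulting block we turn the start times of the benchmark into a fractional schedule that fits on the machines left free by the earlier blocks. This takes four phases. Phase~1 uses up idle machine time by advancing jobs. Phase~2 repays borrowed machine time by delaying all jobs of the block. Phase~3 passes from constraints on cumulative volume to constraints on single slots. Phase~4 creates a safety margin and places the jobs that are left at the end of the block. Throughout this section we fix a realization in $\G$.

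\paragraph{Details.}
Fix an offset $r\in\{0,\dots,H-1\}$. Let $i_k=r+kH$ for $k=0,\dots,k^*$, where $k^*$ is maximal with $i_{k^*}\le L$. Write
\[
A^k=A_{i_k},\quad R^k=R_{i_k},\quad B^k=A^{k+1}\setminus A^k,\quad\tau_k=KT_{i_k},\quad\beta_k=\tau_k\,w(R^k).
\]
Then $A^0=\emptyset$ and $A^{k^*}=J$, so the \emph{blocks} $B^k$ partition $J$. Also $\tau_0\le W$ and $4\tau_{k^*}\le W^5$. The quantity $\beta_k$ is the cost of making all unselected jobs wait at boundary $k$. For $t\ge\tau_k$, the number of machines available to block $k$ is
\[
g_k(t)=m-Z_t(A^k).
\]
It is non-decreasing in $t$, and we write $f_k=g_k(\tau_k)$. By Lemma~\ref{lem:safe} with $h=i=i_k$, and trivially for $k=0$,
\begin{equation}\label{eq:fk}
f_k\ge y_{i_k}w(R^k)+m_0/2 .
\end{equation}

\begin{definition}[Admissible schedule]
A \emph{fractional schedule} $x$ for block $k$ consists of numbers $x_{js}\ge0$, for $j\in B^k$ and slots $s\ge\tau_k$, with $\sum_sx_{js}=1$ for each $j$. We put
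\[
\cost(x)=\sum_{j,s}w_j\,s\,x_{js},\qquad\load_x(t)=\sum_j\sum_{s\le t}x_{js}Q_j(t-s),\qquad\vol_x(t)=\sum_{j,s}x_{js}e_j(t-s),
\]
so that $\vol_x(t)=\sum_{t'<t}\load_x(t')$. The schedule is \emph{admissible} if it uses only start slots $s<2\tau_{k+1}$ and satisfies $\load_x(t)\le(1-4\ph)g_k(t)$ for all $t\ge\tau_k$.
\end{definition}

The \emph{price} at boundary $k$ is $\lambda_k=\max_{k'\ge k}w(R^{k'})/f_{k'}$. Prices are non-increasing in $k$.

\begin{lemma}\label{lem:price}
For all $k$ we have $w(R^k)\le\lambda_kf_k\le2w(R^k)$. Every $j\in A^k$ satisfies
\[
\lambda_ke_j(T_{i_k})\le(1+\gamma)^3w_jT_{i_k}\qquad\text{and}\qquad\lambda_kQ_j(t)\le(1+\gamma)^3w_j\quad\text{for }t\ge T_{i_k}.
\]
\end{lemma}
\begin{proof}
The bound $w(R^k)\le\lambda_kf_k$ holds by definition. Let $k'\ge k$ attain the maximum in $\lambda_k$. By \eqref{eq:fk}, $\lambda_k\le1/y_{i_{k'}}\le1/y_{i_k}$. So the claims on jobs follow from Lemma~\ref{lem:basic}(ii). With $F=A^{k'}\setminus A^k$, (G1) gives
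\[
f_k\le f_{k'}+Z_{\tau_{k'}}(F)\le2f_{k'}+(1+\ph)Q_F(\tau_{k'}).
\]
Multiplying by $\lambda_k$ and using Lemma~\ref{lem:basic}(ii) for stage $i_{k'}$ yields $\lambda_kf_k\le2w(R^{k'})+2w(F)=2w(R^k)$.
\end{proof}

We start from the schedule $x^{k,0}$ that assigns each $j\in B^k$ to the slot $\tilde S_j=\min\{\max\{S_j^*,\tau_k\},\tau_{k+1}\}$. We compare its volume with the slightly inflated capacity
\[
\capa_k(t)=(1+3\ph)\sum_{\tau_k\le t'<t}g_k(t').
\]
The volume that it \emph{borrows} and the volume that it leaves \emph{unused} are
\[
\rho_k=\max_{\tau_k\le t\le\tau_{k+1}}\bigl(\vol_{x^{k,0}}(t)-\capa_k(t)\bigr),\qquad
\sigma_k=\capa_k(\tau_{k+1})+\rho_k-\vol_{x^{k,0}}(\tau_{k+1}).
\]
Both are non-negative. The next lemma says that the benchmark covers the net payments.

\begin{lemma}\label{lem:balance}
$\displaystyle\sum_{k<k^*}(\lambda_k\rho_k-\lambda_{k+1}\sigma_k)\le(1+4\gamma)\sum_{k<k^*}\sum_{j\in B^k}w_j\max\{S_j^*-\tau_{k+1},0\}$.
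\end{lemma}
\begin{proof}
Let $t_k^*$ attain the maximum in $\rho_k$. Define $\pi(t)=\lambda_k$ for $\tau_k\le t<t^*_k$, and $\pi(t)=\lambda_{k+1}$ for $t^*_k\le t<\tau_{k+1}$. Then $\pi$ is non-increasing on $[\tau_0,\tau_{k^*})$, and
\begin{equation}\label{eq:pay}
\lambda_k\rho_k-\lambda_{k+1}\sigma_k=\sum_{\tau_k\le t<\tau_{k+1}}\pi(t)\bigl(\load_{x^{k,0}}(t)-(1+3\ph)g_k(t)\bigr).
\end{equation}
For $\tau_k\le t<\tau_{k+1}$, apply (G2) with $A=A^k$ and $t'=t$. Using $2\delta\le\ph\,g_k(t)$ and Lemma~\ref{lem:price}, we obtain
\[
\pi(t)\Bigl(\sum_{j\in R^k}u_j(t)-(1+3\ph)g_k(t)\Bigr)\le(1+4\gamma)\,w\bigl(\{j\in A^k:S_j^*>t\}\bigr).
\]
Sum this over all $k$ and $t$. The right sides add up to at most the right side of the lemma. On the left, a job $j\in B^k$ contributes $\sum_{\tau_0\le t<\tau_{k+1}}\pi(t)u_j(t)$. If $S_j^*\ge\tau_k$, this equals its contribution to \eqref{eq:pay}. If $\tau_0\le S_j^*<\tau_k$, it is at least that contribution, because delaying $j$ to $\tau_k$ moves each part of its load to a slot with no larger price or beyond $\tau_{k+1}$. These are the only cases, since $S_j^*\ge W\ge\tau_0$.
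\end{proof}

For the four phases we fix $k$ and abbreviate $B=B^k$, $\tau=\tau_k$, $\tau'=\tau_{k+1}$, $T'=T_{i_{k+1}}$, $g=g_k$, $\capa=\capa_k$ and $x^0=x^{k,0}$. Note that $\tau'=KT'=2^H\tau$, and hence $\ph\,\tau'w(B)\le\beta_k$.

\subsection{Phase 1: Using idle time}

\defbox{\textbf{Schedule $x^1$:} Among the fractional schedules that start each $j$ in slots $s\le\tilde S_j$ and satisfy $\vol_x(t)\le\capa(t)+\rho_k$ for all $\tau\le t\le\tau'$, take one of minimum cost.}

\begin{lemma}\label{lem:ph1}
$\cost(x^1)\le(1+5\gamma)\cost(x^0)-\lambda_{k+1}\sigma_k+O(\beta_k+\beta_{k+1})$.
\end{lemma}
\begin{proof}
Let $\sigma'=\capa(\tau')+\rho_k-\vol_{x^1}(\tau')$ be the volume that is still unused. We first show that it is small. Since $\vol_{x^1}\ge\vol_{x^0}$, the constraint at $t^*_k$ is tight. Let $t^\circ\le\tau'$ be the last time with a tight constraint. No mass starts after $t^\circ$, as otherwise a little of it could be advanced by one slot. Thus $\load_{x^1}(t)\ge Q_B(\tau')$ for $t^\circ\le t<\tau'$. For these $t$, (G1) gives
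\[
(1+3\ph)g(t)\le(1+3\ph)\bigl(f_{k+1}+Z_{\tau'}(B)\bigr)\le2f_{k+1}+(1+5\ph)Q_B(\tau').
\]
So $\sigma'\le\tau'(2f_{k+1}+5\ph\,Q_B(\tau'))$, and Lemma~\ref{lem:price} yields $\lambda_{k+1}\sigma'=O(\beta_k+\beta_{k+1})$.

Next we show that using volume reduces the cost. Advancing job $j$ from $\tilde S_j$ to $s$ increases the volume up to $\tau'$ by
\[
e_j(\tau'-s)-e_j(\tau'-\tilde S_j)\le(\tilde S_j-s)\,Q_j(T')+e_j(T')\cdot\one[\tilde S_j>\tau'-T'].
\]
If $\tilde S_j>\tau'-T'$, then $T'\le2\tilde S_j/K$. Multiplying by $\lambda_{k+1}x^1_{js}$, summing, and using Lemma~\ref{lem:price}, we get
\[
\lambda_{k+1}(\sigma_k-\sigma')\le(1+4\gamma)\bigl(\cost(x^0)-\cost(x^1)\bigr)+\tfrac4K\cost(x^0).
\]
Rearranging proves the lemma.
\end{proof}

\subsection{Phase 2: Repaying borrowed time}

\defbox{\textbf{Schedule $x^2$:} Delay all mass of $x^1$ by $d=\lceil\rho_k/f_k\rceil$ slots. Mass that would start after $\tau'$ is placed at $\tau'$.}

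\begin{lemma}\label{lem:ph2}
We have $\vol_{x^2}(t)\le\capa(t)$ for all $\tau\le t\le\tau'$, and $\cost(x^2)\le\cost(x^1)+\lambda_k\rho_k+\beta_k$.
\end{lemma}
\begin{proof}
For $t\le\tau'$ we have $\vol_{x^2}(t)=\vol_{x^1}(t-d)$. This is $0$ if $t-d<\tau$. Otherwise it is at most $\capa(t-d)+\rho_k\le\capa(t)$, because $g\ge f_k$. The cost grows by at most $d\,w(B)\le(\rho_k/f_k+1)\,w(R^k)$. Now apply Lemma~\ref{lem:price}.
\end{proof}

\subsection{Phase 3: From volumes to loads}

\defbox{\textbf{Schedule $x^3$:} Among the fractional schedules with start slots in $[\tau,\tau']$, with cost $\cost(x^2)$, and with $\vol_x(t)\le\capa(t)$ for all $\tau\le t\le\tau'$, take one that maximizes $\sum_{j,s}s^2x_{js}$.}

\begin{lemma}\label{lem:ph3}
$\load_{x^3}(t)\le(1+3\ph)g(t)$ for all $\tau\le t<\tau'$.
\end{lemma}
\begin{proof}
Suppose that $x^3_{js}>0$ for some $\tau<s<\tau'$ and that $\vol_{x^3}(s)<\capa(s)$. Move a little of this mass in equal parts to $s-1$ and $s+1$. The cost stays the same, and so does the volume at times before $s$. By concavity of $e_j$, the volume at times after $s$ does not increase. But $\sum s^2x_{js}$ increases, a contradiction.

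So if mass starts in a slot $t<\tau'$, then $\vol_{x^3}(t)=\capa(t)$; for $t=\tau$ both sides are $0$. In this case $\load_{x^3}(t)\le\capa(t+1)-\capa(t)=(1+3\ph)g(t)$. In any other slot the load is at most that of the preceding slot, and $g$ is non-decreasing.
\end{proof}

\subsection{Phase 4: Placing the leftover jobs}

Let $\Psi_k=\sum_{i=i_k}^{i_{k+1}-1}T_iw(R_i)$, so that $n_{i_{k+1}}=\gamma^{16}\Psi_k/T'$. If $x^3$ is expensive, we follow the skeleton. Otherwise little mass is left at $\tau'$, and it fits on the machines kept free for the dummy weight.

\defbox{\textbf{Schedule $x^4$:}
\begin{enumerate}[label=(\roman*),nosep]
\item If $\cost(x^3)\ge\tau w(B)+8\Psi_k$, then for $i_k<i\le i_{k+1}$ spread each job of $B_i$ uniformly over the slots $\tau+3T_i\le s<\tau+4T_i$.
\item Otherwise put $x^4_{js}=(1-8\ph)x^3_{js}$ for $s<\tau'$. Spread the remaining mass $p_j$ of each job uniformly over the $\gamma\tau'$ slots that begin with $\tau'+T'$.
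\end{enumerate}}

\begin{lemma}\label{lem:ph4}
The schedule $x^4$ is admissible, and $\cost(x^4)\le(1+2\gamma)\cost(x^3)+O(\beta_k)$.
\end{lemma}
\begin{proof}
In both cases all start slots are below $2\tau'$. We use that $1/(1+5\ph)\le1-4\ph$, and that a job spread uniformly over $z$ consecutive slots has load at most $e_j(z)/z$ in every slot.

(i) The cost is at most $\tau w(B)+4\sum_iT_iw(B_i)\le\tau w(B)+8\Psi_k\le\cost(x^3)$. Consider a slot $t$ with positive load, and let $i\le i_{k+1}$ be maximal with $t\ge\tau+3T_i$. The block's jobs from stages before $i$ started at least $T_i$ slots before $t$. So Lemma~\ref{lem:safe} with $h=i_k$ gives
\[
(1+5\ph)\load_{x^4}(t)\le\sum_{j\in A_i\setminus A^k}o_{ji}\le m-Z_{T_i}(A^k)\le g(t).
\]

(ii) The mass of $x^3$ at $\tau'$ moves to slots below $(1+2\gamma)\tau'$, and a further mass of at most $8\ph$ per job moves to slots below $2\tau'$. This proves the cost bound. For $t<\tau'+T'$, Lemma~\ref{lem:ph3} gives $\load_{x^4}(t)\le(1-8\ph)(1+3\ph)g(t)\le(1-4\ph)g(t)$, since nothing starts in $[\tau',\tau'+T')$.

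For the later slots we bound the leftover weight. By the case assumption, $\sum_jw_jx^3_{j\tau'}\le8\Psi_k/(\tau'-\tau)\le16\Psi_k/\tau'$. Also $8\ph\,w(B)\le8\ph\Psi_k/T_{i_k}\le\Psi_k/\tau'$. Hence $\sum_jw_jp_j\le17\Psi_k/\tau'$. For $t\ge\tau'+T'$,
\[
\load_{x^4}(t)\le\sum_{j\in B}\Bigl((1-p_j)Q_j(T')+p_j\frac{e_j(\gamma\tau')}{\gamma\tau'}\Bigr)\le Q_B(T')+\sum_{j\in B}p_j\frac{e_j(T')}{\gamma\tau'} .
\]
Let $i=i_{k+1}$. By Lemma~\ref{lem:basic}(ii), $(1+5\ph)e_j(T')\le2y_iw_jT'$. So $1+5\ph$ times the last sum is at most
\[
\frac{34\,y_i\Psi_k}{\gamma K^2T'}=34\gamma^{17}\,\frac{y_i\Psi_k}{T'}\le n_iy_i .
\]
Lemma~\ref{lem:safe} with $h=i_k$ now gives $(1+5\ph)\load_{x^4}(t)\le m-Z_{T'}(A^k)\le g(t)$.
\end{proof}

\subsection{Putting all phases together}

\begin{theorem}\label{thm:structure}
For every realization in $\G$ and every offset $r$, the blocks have admissible fractional schedules of total cost at most $(1+8\gamma)\,\Gamma+O\bigl(\sum_k\beta_k\bigr)$.
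\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:ph1} and~\ref{lem:ph2}, the schedule $x^3$ of block $k$ has cost at most
\[
(1+5\gamma)\sum_{j\in B^k}w_j\tilde S_j+\lambda_k\rho_k-\lambda_{k+1}\sigma_k+O(\beta_k+\beta_{k+1}).
\]
Sum over $k$ and apply Lemma~\ref{lem:balance}. For $j\in B^k$ we have $\tilde S_j+\max\{S_j^*-\tau_{k+1},0\}\le S_j^*+\tau_k$. So the sum is at most $(1+5\gamma)\Gamma+O(\sum_k\beta_k)$. Lemma~\ref{lem:ph4} completes the proof.
\end{proof}

\section{Linear Programming Algorithm}\label{sec:lp}

At the beginning of block $k$ the policy knows $f_k$ but not the later values of $g_k$. It uses the prediction
\[
\tilde g_k(t)=f_k+Q_{A^k}(\tau_k)-Q_{A^k}(t).
\]
On $\G$ we have $|g_k(t)-\tilde g_k(t)|\le\ph\,\tilde g_k(t)$ for $\tau_k\le t<2\tau_{k+1}$, by (G1) and $\delta\le\ph f_k$. Let $\mathrm{LP}_k$ be the linear program that minimizes $\cost(x)$ over the fractional schedules for block $k$ with start slots below $2\tau_{k+1}$, subject to
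\[
\load_x(t)\le(1-3\ph)\,\tilde g_k(t)\qquad\text{for }\tau_k\le t<2\tau_{k+1}.
\]
Since $(1-4\ph)(1+\ph)\le1-3\ph$, on $\G$ every admissible schedule is feasible for $\mathrm{LP}_k$. Block $k$ is executed with the delay $\theta_k=2(\tau_1+\dots+\tau_k)\le4\tau_k$.

\defbox{\textbf{The policy.} Draw $r$ uniformly from $\{0,\dots,H-1\}$. For $k=0,\dots,k^*-1$, at time $\theta_k+\tau_k$:
\begin{enumerate}[nosep]
\item Compute the skeleton up to stage $i_{k+1}$, and an optimal solution $x$ of $\mathrm{LP}_k$.
\item Independently for each $j\in B^k$, draw a slot $s$ with probability $x_{js}$, and plan to start $j$ at time $\theta_k+s$ on any free machine.
\end{enumerate}
If a linear program is infeasible or a job finds no free machine, \emph{abort}: from then on, start any remaining job whenever a machine is free.}

\begin{lemma}\label{lem:policy}
The policy is non-anticipatory and runs in time polynomial in $W$ and the input size. It aborts with probability at most $2W^{-30}$.
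\end{lemma}
\begin{proof}
All jobs of $A^k$ start before time $\theta_k$. So at time $\theta_k+\tau_k$ the policy knows, for every $j\in A^k$ and $t\le\tau_k$, whether $X_j>t$. This determines $f_k$ and all numbers that the skeleton reads up to stage $i_k+H$. There are $O(\ell)$ stages, each with at most $N+|\mathcal Y|$ operations, and every linear program has at most $NW^5$ variables.

The program $\mathrm{LP}_k$ is determined by $r$, $k$, $f_k$ and the run of the skeleton, so there are $2^{O(\ell^2)}$ possible programs. Let each job draw its slot using one uniform random number. For a fixed feasible program and a fixed slot $t$, the number of the block's jobs that occupy $t$ is a sum of independent indicators with mean at most $(1-3\ph)\tilde g_k(t)$. By inequality \eqref{eq:chernoff} in the appendix and a union bound, with probability at least $1-W^{-30}$ none of these numbers exceeds $(1+\ph)(1-3\ph)\tilde g_k(t)+\delta$.

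Suppose that this event and $\G$ both hold. By Theorem~\ref{thm:structure}, all linear programs are feasible. At time $\theta_k+t$, with $\tau_k\le t<2\tau_{k+1}$, the jobs of block $k$ need at most $(1-\ph)\tilde g_k(t)\le g_k(t)$ machines. The jobs of $A^k$ were started more than $t$ slots earlier, so they occupy at most $Z_t(A^k)=m-g_k(t)$ machines. Hence the policy does not abort.
\end{proof}

We can now prove the main result.

\mainthm*
\begin{proof}
Let $S_j$ be the start times of the policy. Let $\mathcal F$ be the event that $\G$ fails or the policy aborts. By the proof of Lemma~\ref{lem:policy}, $\Pr[\mathcal F]\le2W^{-30}$.

The skeleton, the event $\G$ and the benchmark do not depend on $r$, and each index $i\le L$ is a boundary for exactly one value of $r$. By Theorem~\ref{thm:skeleton},
\[
\E\Bigl[\one_\G\sum_k\beta_k\Bigr]=\frac KH\,\E[\one_\G\Psi]=O(\gamma)\,\OPT .
\]
The linear programs are functions of $r$ and the processing times. Given these, the expected weighted sum of the slots drawn in block $k$ is the value of $\mathrm{LP}_k$. The delay $\theta_k$ adds at most $4\beta_k$. By Theorem~\ref{thm:structure},
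\[
\E\Bigl[\one_{\overline{\mathcal F}}\sum_jw_jS_j\Bigr]\le(1+8\gamma)\,\E[\Gamma]+O(\gamma)\,\OPT .
\]

It remains to bound the contribution of $\mathcal F$. All planned starts, and any abort, occur by time $W^5$. Let $X_{(2)}$ be the second largest processing time. Some machine never runs the largest job, and after an abort this machine is busy until the last job has started. So $S_j\le W^5+NX_{(2)}$ always holds. By independence and Markov's inequality,
\[
\E[\one_{\mathcal F}X_{(2)}]\le W^{10}\Pr[\mathcal F]+\sum_{j\ne j'}\E[X_j]\Pr[X_{j'}>W^{10}]=O(W^{-4}).
\]
Hence $\E[\one_{\mathcal F}\sum_jw_jS_j]=O(1)$. By Lemma~\ref{lem:bench}, the cost of the policy on the original instance is at most
\[
\mu+(1+8\gamma)(\OPT-\mu+3W^2)+O(\gamma)\,\OPT+O(1)=(1+O(\gamma))\,\OPT,
\]
where we used $\OPT\ge\mu=W^3$. The benchmark was an arbitrary policy, so choosing $\gamma=\Theta(\eps)$ small enough proves the theorem.
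\end{proof}

\section{Conclusion}

Once $m$ is at least polylogarithmic in $N$, neither high variance nor the gradual revelation of processing times prevents a near-optimal policy from being computed efficiently. The proof needs many machines for two reasons. Concentration requires a reserve of order $\log^2W$ machines, and Lemma~\ref{lem:anti} requires this reserve to be small compared with $\sqrt{m/\log W}$. We have not optimized the exponent $5$ or the constant $C_\eps$, which is far too large for practical use. It remains open whether $m\ge C_\eps\log N$ suffices, and whether $W$ can be replaced by $N$ for arbitrary weights. For Bernoulli-type jobs with unit weights, the question of a PTAS is now confined to instances with at most polylogarithmically many machines.

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:bench}]
Number the jobs in the order in which the benchmark starts them, and let $s_p$ and $x_p$ be the original start time and processing time of the $p$-th job. By non-anticipativity, the identity of this job and $s_p$ are determined by the coins and $x_1,\dots,x_{p-1}$. Give it the start time $\lceil s_p\rceil+2(p-1)+W$, on the same machine. With its rounded processing time it ends by $s_p+x_p+2p+W$. A later job $p'$ on that machine has $s_{p'}\ge s_p+x_p$ and $p'-1\ge p$, so it does not start before this time. Each start time grows by at most $3W$, which gives the bound on $\E[\Gamma]$.
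\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Let $Y$ be a sum of indicator variables that are revealed one after another, and let $P$ be the sum of their conditional means given the past. For every real $z$, the partial sums make $\exp(zY-(e^z-1)P)$ a supermartingale, so its expectation is at most $1$. Markov's inequality with $z=\ln(1+\ph)$ and with $z=-\ph$ gives
\begin{equation}\label{eq:chernoff}
\Pr[\,|Y-P|>\ph P+\delta\,]\le2e^{-\ph\delta/2}=2e^{-\ell^2/(2\ph)} .
\end{equation}
For independent indicators this is (G1).

For (G2), fix $A$ and $t\le t'$, and reveal the jobs in the order of Lemma~\ref{lem:bench}. Let $Y_1$ count the jobs outside $A$ that occupy slot $t$ in the benchmark. Let $Y_2$ count the jobs $j\in A$ with $S_j^*>t$ and $X_j>t'$. The corresponding sums of conditional means are $\sum_{j\notin A}u_j(t)$ and $\sum_{j\in A:\,S_j^*>t}Q_j(t')$. Every $j\in A$ with $S_j^*\le t$ and $X_j>t'$ occupies slot $t$, so $Y_1+Z_{t'}(A)-Y_2\le m$. Applying \eqref{eq:chernoff} to $Y_1$ and $Y_2$ gives (G2). A union bound over the $O(2^{20\ell^2}W^{10})$ events completes the proof.
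\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anti}]
Let $Z=\sum_jI_j$ with $\E[I_j]=q_j\le1/2$, and let $\zeta=11\sqrt{m\ell}$. Our assumption on $m$ implies $D\le\zeta$ and $48\zeta D\le m$. If $\E[Z]<m'-2\zeta$, then $\Pr[Z\ge m'-D]\le W^{-40}$ by a Chernoff bound, and we are done.

Otherwise let $Y=\sum_j\frac{q_j}{1-q_j}(1-I_j)$. This is a sum of independent variables in $[0,1]$ with $\E[Y]=\E[Z]$. So $\Pr[Y<m'-3\zeta]\le W^{-40}$, again by a Chernoff bound. Write $p_k=\Pr[Z=k]$. Then
\[
(k+1)p_{k+1}=\sum_jq_j\Pr[Z-I_j=k]=\E\bigl[Y\cdot\one[Z=k]\bigr]\ge(m'-3\zeta)(p_k-W^{-40}).
\]
For $m'-D\le k<m'+3D$, the ratio $(m'-3\zeta)/(k+1)$ lies between $1-12\zeta/m\ge1-1/(4D)$ and $1$. Hence $p_{k+1}\ge(1-1/(4D))p_k-W^{-40}$. Iterating $2D$ times gives $p_{k+2D}\ge p_k/2-2DW^{-40}$ for $m'-D\le k<m'+D$. Summing over these $k$,
\[
\Pr[m'-D\le Z<m'+D]\le2\Pr[Z\ge m'+D]+8D^2W^{-40}.
\]
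Since $D^2\le m<W$, the lemma follows.
\end{proof}

\end{document}
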